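\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{palatino}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\Bog}{\mathrm{Bog}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{General type in arithmetic statistics.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

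\renewcommand{\abstractname}{Abstract.}
\begin{abstract}
We prove that, for every $n\geq 7$, the moduli space of $n$-Selmer elements of exact order $n$ of elliptic curves over $\CC(t)$ of large height is of general type. More generally, the same holds for the space governing the $H$-moment of the Selmer group, for every finite abelian group $H$ of order at least $7$.

Consequently these objects are not parametrized by the integral orbits of a representation, nor by the integral orbits on an invariant subvariety whose equations are in Birch's range for the circle method. The groups of order at most $5$ are exactly those treated by Bhargava-Shankar and Bhargava-Shankar-Swaminathan.
\end{abstract}

\section{Introduction.}

The known parametrizations of Selmer elements by orbits of representations stop at $n = 5$. Bhargava-Shankar \cite{BS} used them to show that the $n$-Selmer groups of elliptic curves over $\Q$ have average size $\sum_{m\mid n} m$ for $n\leq 5$, and Bhargava-Shankar-Swaminathan \cite{BSS} used one more to bound the second moment for $n = 2$. The predictions of \cite{PR, BKLPR} cover every $n$ and every moment. Knowing the first moment for infinitely many $n$ would already show that almost all elliptic curves have rank at most $1$.

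For larger $n$ the coefficients of the equations of a genus one curve of degree $n$ are constrained by syzygies, so one is led to orbits on a subvariety of a representation. Alp\"oge \cite{Alp}, building on work of Ruth, showed how to count such orbits when the subvariety is a quadric, by inserting the circle method into Bhargava's technique (see also \cite{ABS}). One may therefore hope that a well-chosen subvariety of low degree would reach the remaining averages.

We show that there is a geometric obstruction to this hope, and that it is present from $n = 7$ onwards. The parametrizations in use are algebraic, and so they work over $\CC(t)$ as well as over $\Q$. Over $\CC(t)$ the Selmer elements of a given height form an algebraic variety, and a parametrization of low degree covers that variety by rational curves. We prove that it is of general type.

\subsection{Main theorem.}

Let $V$ be the space of pairs $(A,B)$ of complex binary forms of degrees $4d$ and $6d$, which we write as polynomials in $t$. Put
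$$E : y^2 = x^3 + Ax + B,\qquad \Delta := 4A^3 + 27B^2,\qquad N := \deg\Delta = 12d.$$
The group $G := \PGL_2\times \mathbb{G}_m$ acts on $V$, the second factor by $(\lambda^2A,\lambda^3B)$. Let $V^\circ$ be the locus where $\Delta$ is squarefree. On $V^\circ$ the Weierstrass surface $X\to\PP^1$ is smooth with $N$ nodal fibres. A Selmer class is then an $E[n]$-torsor on $\{\Delta\neq 0\}$ which is trivial near each puncture, and
$$\Sel_n(E/\CC(t)) = \Lambda\otimes \tfrac{1}{n}\Z/\Z,$$
where $\Lambda\subseteq H^2(X,\Z)$ is the orthogonal complement of the zero section and the fibre (see \cite{dJF, Lan}).

Let $H$ be a finite abelian group. The injections $\iota : H\to\Lambda\otimes\Q/\Z$, taken up to sign, form a $G$-equivariant finite \'etale cover of $V^\circ$. Write $M_{H,d}$ for its quotient by $G$. This is the coarse moduli space of such elliptic curves together with a copy of $H$ in the Selmer group, and it has dimension $10d-2$. Over a finite field, counting its points is the problem of the $H$-moment.

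\begin{thm}\label{main}
Let $H$ be a finite abelian group with $|H|\geq 7$. Then: for all sufficiently large $d$, every component of $M_{H,d}$ is of general type.
\end{thm}

The nontrivial groups left out are $\Z/2$, $\Z/3$, $\Z/4$, $\Z/5$, and $(\Z/2)^2$, which are those of \cite{BS, BSS}, together with $\Z/6$. We prove nothing about $\Z/6$, for which our key inequality degenerates to an equality.

In particular no component is dominated by a vector space, or by any rationally connected variety. The following consequence is adapted to subvarieties, and requires neither smoothness nor the expected dimension.

\begin{cor}\label{nogo}
Let $H$ and $d$ be as in Theorem \ref{main}. Let $Y$ be an irreducible component of the zero locus in $\mathbb{A}^R$ of polynomials of degrees $e_1,e_2,\ldots$, and suppose that $Y$ dominates a component of $M_{H,d}$. Then:
$$R - \sum_i e_i\leq \dim Y - \dim M_{H,d}.$$
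\end{cor}

\begin{proof}
Let $y\in Y$ be very general. The union of the lines through $y$ in the zero locus is cut out by at most $\sum e_i$ equations. These lines lie in $Y$. They are contracted, because no rational curve passes through a very general point of a variety of general type.
\end{proof}

To apply this, suppose that the objects in question are represented by models with $r$ coordinates, subject to equations of degrees $d_1,\ldots,d_c$. Suppose also that, as for the known parametrizations, over $\CC(t)$ the general object of height $d$ has an integral model whose coordinates are forms of degree $e + O(1)$, and that this model is unique up to $O(1)$ parameters. Then $e\to\infty$ with $d$, and $R - \sum e_i = (r - \sum d_i^2)e + O(1)$. So Corollary \ref{nogo} forces
$$d_1^2 + \cdots + d_c^2\geq r.$$
This excludes every system in the range of Birch's theorem \cite{Birch}. For quadrics it excludes the whole range $r > 4c$ in which square-root cancellation would suffice for the circle method.\footnote{The theorem obstructs parametrizations only. It casts no doubt on the conjectured averages, and says nothing about methods of other kinds, such as homological stability over function fields.}

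\subsection{Main technique.}

Give $A$ and $B$ weights $4$ and $6$. The weighted projective space of pairs $(A,B)$ has canonical class of weight $-52d + O(1)$, and the Selmer cover is branched along the divisor where $X$ has a node. We would like the ramification divisor to outweigh $52d$.

A Selmer class of order $n$ is a genus one fibration inside a $\PP^{n-1}$-bundle over $\PP^1$. In a family, Bogomolov's inequality bounds the second Chern class of this bundle from below. That Chern class is the sum of a negative global term and of positive local terms coming from the ramification. Averaging over the elements of $H$ with suitable weights, we find that the ramification divisor has weight at least about $\rho\cdot d$, for an explicit $\rho > 60(1 - 1/|H|)$. For $H = \Z/2,\ldots,\Z/7$ one gets
$$\rho = 32,\quad 42,\quad 47,\quad 49\tfrac13,\quad 52,\quad 52\tfrac27.$$

This produces pluricanonical forms which are regular in codimension one on the cover, and the remaining problem is to extend them to a smooth compactification. In the ``bulk'', where $X$ has a versally deformed set of rational double points, the cover has canonical singularities. In the ``tail'', which includes the non-minimal Weierstrass equations, we do not attempt to describe the cover. Instead we bound the discrepancy of an arbitrary divisorial valuation by using a random subset of the roots of $\Delta$ as coordinates.

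\section{Acknowledgments.}

The geometric study of Selmer elements is due to de Jong \cite{dJ}, de Jong-Friedman \cite{dJF}, and Landesman \cite{Lan}. The latter two works determine the components of the $n$-Selmer spaces. The closest earlier work is \cite{dJF}, which also finds the generic splitting type of the projective bundles we use. We include a short proof of the weaker statement that we need, in the spirit of the isomonodromy arguments of Landesman-Litt \cite{LL}. For $d = 2$ our spaces are orthogonal modular varieties, whose Kodaira dimensions have been studied by automorphic methods (see \cite{Ma}). We know of no earlier general type result in the regime relevant to arithmetic statistics, where $H$ is fixed and $d\to\infty$.

The overall strategy is that of Harris-Mumford \cite{HM}. Bogomolov expressions appear as classes of Maroni and syzygy divisors on Hurwitz spaces in \cite{DP, vdGK}. The threshold $\sum d_i^2$ is familiar from Starr's work on spaces of rational curves \cite{Starr}, and the language of clusters is borrowed from \cite{DDMM}.

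\section{Degenerations and clusters.}\label{setup}

Fix $H$ and a component $M$ of $M_{H,d}$. Throughout, $d$ is large and $o(1)$ refers to $d\to\infty$. Write $\Res := \Res(A,B)$ and $\disc := \disc(\Delta)$.

Let $V^\flat\subseteq V$ be the open set on which the roots of $\Delta$ have multiplicity less than $N/2$, the stabilizer in $G$ is trivial, $X$ has only rational double points, and $V$ maps smoothly to the product of their miniversal deformation spaces. Let $M^\flat$ be the normalization of the smooth variety $V^\flat/G$ in $\CC(M)$.

\begin{lem}\label{canonical}
$M^\flat$ has canonical singularities.
\end{lem}

\begin{proof}
The product of the deformation spaces is $\mathfrak{h}/W$ for a Weyl group $W$, and the family has a simultaneous resolution after pulling back to $\mathfrak{h}$ \cite{Bri}. There $\Lambda$ is constant. So, up to smooth factors, $M^\flat$ is locally $\mathfrak{h}/W'$ for a subgroup $W'\subseteq W$. Let $W''\subseteq W'$ be generated by the reflections. Then $\mathfrak{h}/W''$ is an affine space, on which $W'/W''$ acts without reflections through a representation defined over $\mathbb{R}$. The age of a nontrivial element is half the codimension of its fixed space, hence at least $1$, and the Reid-Tai criterion applies.
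\end{proof}

Let $\Mbar$ be a smooth projective variety containing a resolution of $M^\flat$ as an open subset. Let $D\subseteq\Mbar$ be a prime divisor and $\nu := \mathrm{ord}_D$. Let $K$ be the fraction field of the strict henselization at $D$, with uniformizer $\pi$, so that $\Kbar = \bigcup_f K(\pi^{1/f})$. Since $\mathrm{Br}(K) = 0$, the generic point of $M$ is represented by some $(A,B)\in V(K)$.

The roots $t_1,\ldots,t_N$ of $\Delta$ span a subtree of the tree of discs over $\Kbar$. It has a point $o$ from which no direction contains more than $N/2$ roots. If such points fill an edge we take its midpoint, so that $o$ is always Galois invariant. Call a $G(\Kbar)$-translate of $(A,B)$ \emph{normalized} if $o$ is the unit disc, all the $t_i$ are integral, and $\min(3\nu(A),2\nu(B)) = 0$. Unless we say otherwise $(A,B)$ is normalized. Put $\varphi_0 := \nu(\Delta)\geq 0$, which is also the valuation of the leading coefficient of $\Delta$.

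Extend $\nu$ to differential forms over $\Kbar$ using the lattice $\Omega^1(\log D)$. Thus $\nu(dF)\geq\nu(F)$ for $F\in\Kbar$, and $\nu = \mathrm{ord}_D + 1$ on rational forms of top degree on $\Mbar$. Let $\Omega$ be the contraction of the volume form $dA\,dB$ of $V$ with a basis of $\mathrm{Lie}(G)$, and set
$$a = a(D) := \nu(\Omega),$$
where $\Omega$ is pulled back by the normalized $(A,B)$. Both $\Omega$ and $\disc$ are $\PGL_2$-invariant, with $\mathbb{G}_m$-weights $26d+5$ and $12(N-1)$. So a power of $\Omega\cdot\disc^{-\chi}$ is a rational pluricanonical form on $\Mbar$, and
\begin{equation}\label{K}
K_{\Mbar}\sim_\Q\sum_D\bigl(a - \chi\,\nu(\disc) - 1\bigr)D,\qquad \chi := \frac{13N+30}{72(N-1)}.
\end{equation}

A \emph{cluster} is a proper subset $c$ of the roots, of size $k_c\geq 2$, which is cut out by a disc. Thus $k_c\leq N/2$. Its \emph{edge} is the segment of discs cutting it out, and $\ell_c$ is the length of that segment with respect to $\nu$. For a disc $v$ with Gauss valuation $\nu_v$, put
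$$h(v) := \min(3\nu_v(A),2\nu_v(B)),\qquad \varphi(v) := \nu_v(\Delta) - h(v)\geq 0.$$
Let $\mu_c$ and $m_c = k_c - \mu_c$ be the slopes of $h$ and $\varphi$ as $v$ shrinks along the edge of $c$. (The next proof shows that they are constant.) Finally put
$$\kappa_c := \frac{k_c(N-k_c)}{N-1},\qquad \av{F} := \sum_c\ell_cF_c,\qquad [F] := \sum_D\av{F}\cdot D,$$
where $F$ is any function of clusters.

\begin{lem}\label{tree}
We have $3\nu(A(t_i)) = 2\nu(B(t_i)) = \sum_{c\ni t_i}\ell_c\mu_c$, and
\begin{align*}
\av{m\mu} &= -N\varphi_0, & \av{k\mu} &= \av{k^2-m^2} + N\varphi_0,\\
6\nu(\Res) &= \av{k\mu} + N\varphi_0, & \nu(\disc) &= \av{k(k-1)} + (2N-2)\varphi_0.
\end{align*}
Consequently $[\kappa - m^2]\sim_\Q 0$. If $k_c = 2$, then $m_c = 2$, $m_c = 0$, or $m_c\leq -4$.
\end{lem}

\begin{proof}
Given $v$, rescale so that $v$ is the unit disc and $h(v) = 0$, and let $\bar A,\bar B$ be the reductions. The slope of $h$ entering $v$ is $\max(3\deg\bar A,2\deg\bar B)$. The slopes leaving $v$ are the numbers $\min(3\,\mathrm{ord}\,\bar A,2\,\mathrm{ord}\,\bar B)$ at the finite points. The first minus the sum of the others is the degree of the map $(\bar A^3:\bar B^2)$, which we call the mass of $v$. Since $h$ is constant near each point of $\Kbar$, its slope at a disc is the total mass inside that disc.

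If $v$ has positive mass then $(\bar A,\bar B)$ defines a non-isotrivial elliptic curve. So $\varphi(v) = 0$. Moreover $\bar\Delta$ has at least two distinct finite zeros, because elliptic curves over $\mathbb{G}_m$ are isotrivial. Hence $v$ is either $o$ or the smallest disc containing some cluster. The total mass is $N$. This gives the formula for $A(t_i)$ and $B(t_i)$, and also
$$\av{m\mu} = \sum_v\mathrm{mass}(v)\,(\varphi(v) - \varphi_0) = -N\varphi_0.$$
The other three identities follow from $k\mu = k^2 - m^2 - m\mu$, from $\Res(\Delta,A) = \mathrm{const.}\cdot\Res^2$, and from the definition of $\disc$. They show that $[\kappa - m^2]$ is the divisor of $\Res^6\cdot\disc^{-N/(N-1)}$, which has weight zero.

Let $k_c = 2$, and reduce at the smallest disc containing $c$. If $\mu_c > 0$ then $\bar\Delta$ has degree $2$. So either $\deg\bar A = 0$ and $\deg\bar B = 1$, in which case $\mu_c = 2$, or the leading terms of $4\bar A^3$ and $27\bar B^2$ cancel, in which case $6\mid\mu_c$.
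\end{proof}

Let $k_c = 2$, and consider a nearby surface over a disc in $\PP^1(\CC)$ containing just these two roots. Each vanishing cycle determines a cyclic subgroup $\boldsymbol{\mu}_n\subseteq E[n]$. The torsors on the twice punctured disc which are trivial near both punctures are classified by the quotient of $E[n]$ by the sum of these two subgroups.
\begin{itemize}
\item If $m_c = 0$ we call $c$ a \emph{cuspidal pair}. The rescaled limit is $y^2 = x^3 - 3x + 2t$. The vanishing cycles form a basis, the two monodromies generate $\SL_2(\Z)$, and all Selmer classes are trivial on the disc.
\item If $m_c = 2$ we call $c$ a \emph{nodal pair}. The rescaled limit is a constant nodal cubic, so the vanishing cycles agree. Restriction to the disc gives a character $x_c : H\to\Q/\Z$, defined up to sign.
\end{itemize}

There are two divisors in $V - V^\circ$, and we will need the divisors $D$ of $M^\flat$ above them. Each has $\varphi_0 = 0$ and a single cluster, of size two. Along $\Res = 0$ the surface is generically smooth, so the cover is unramified and $a = 1$. By Lemma \ref{tree} the pair is cuspidal, with $\ell = 3/2$.

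Along the other divisor $X$ acquires a node. The pair is nodal, $a$ is the ramification index, and $\ell = a/2$. The monodromy is the reflection $s\mapsto s + (s\cdot\gamma)\gamma$ in the vanishing class $\gamma\in\Lambda$. We have $x_c(s) = \pm s\cdot\gamma$, since $\gamma$ and the fibre span the second homology over the disc. If $x_c\neq 0$, then the reflection moves $\iota$. In that case $a = 2$ unless the reflection sends $\iota$ to $-\iota$, and if it does we call $D$ \emph{special}. Let $S$ be the sum of the special divisors. Note that $S = 0$ if $2H = 0$.

\section{Proof of Theorem \ref{main}.}

\subsection{Reduction to two estimates.}

If $H'\subseteq H$, then each component of $M_{H,d}$ is finite over a component of $M_{H',d}$. So we may assume that all proper subgroups of $H$ have order at most $6$. Thus $|H|$ is a prime $\geq 7$ or one of $8,9,10,12,15,25$. Put $\delta := 10^{-4}$. We prove the following two lemmas in Sections \ref{bogsection} and \ref{discsection}, respectively.

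\begin{lem}[The Bogomolov estimate.]\label{bog}
There are rational numbers $0<\theta<1$ and $0<\tau<\frac{13}{30} + 4\delta$, depending only on $H$, with the following property. Let
$$b_c := \begin{cases}\frac{13}{18} + \frac{20}{3}\delta & c\text{ a cuspidal pair},\\ 4\tau - \theta\cdot\one_{x_c\neq 0} & c\text{ a nodal pair},\\ 0 & \text{otherwise}.\end{cases}$$
Then: $[(\tau+\delta)\kappa - b] - S$ is big for all large $d$.
\end{lem}

\begin{lem}[The discrepancy estimate.]\label{discrepancy}
Let $D\subseteq\Mbar$ be a prime divisor, and let $w$ be the number of roots of $\Delta$ moved by $\mathrm{Gal}(\Kbar/K)$. Let
$$Q_\xi := \frac{13}{72}k^2 + \frac{5}{12}k + \frac{\xi k(1-\xi k)}{2} + \left(\frac{11}{36} + \frac{\xi}{6}\right)m^2 - \frac98.$$
Then:
\begin{equation}\label{disc1}
a\geq(2N-2)\chi\varphi_0 + \av{Q_0} + \max\left(0,\ \frac{w}{12} - 1 - \av{k}\right).
\end{equation}
If $\varphi_0 = 0$ and at most $d$ roots lie in clusters, then also $a\geq\av{Q_\xi}$ for all $0\leq\xi\leq\frac16$.
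\end{lem}

Let us deduce Theorem \ref{main} from these. Put $\zeta := \tau - \frac{13}{72} - 2\delta < 0.253$, and
$$f(D) := a - \chi\,\nu(\disc) - \av{(\tau+\delta)\kappa - b} + \zeta\av{\kappa - m^2} + \one_{D\text{ special}}.$$
By \eqref{K} and Lemma \ref{tree},
$$K_{\Mbar}\sim_\Q\bigl([(\tau+\delta)\kappa - b] - S\bigr) + \sum_D(f(D) - 1)D.$$
We will show that $f(D)\geq 1$ unless $D$ is an exceptional divisor of the resolution of $M^\flat$. Then, by Lemma \ref{bog}, $K_{\Mbar}$ becomes big after adding a multiple of those exceptional divisors. By Lemma \ref{canonical}, a pluricanonical form with poles at most along them has no poles at all. So $K_{\Mbar}$ is big, which is the theorem.

We note for later use that, if $\varphi_0 = 0$ and the $k_c$ are bounded, then
\begin{equation}\label{P}
f(D) = a - \av{P} + \one_{D\text{ special}},\qquad P = \frac{13}{72}k^2 + 3\delta k + \zeta m^2 - b + o(1).
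\end{equation}
For a cuspidal pair $P = -\frac23\delta + o(1)$, and for a nodal pair $P = \theta\cdot\one_{x_c\neq0} - 2\delta + o(1)$.

\subsection{The bulk.}

Let $D$ be a divisor of $M^\flat$. If it lies over $V^\circ$ then $f(D) = a = 1$. If it has a cuspidal pair, or a nodal pair with $x_c = 0$, then $a = 1$ and $P<0$. If it has a nodal pair with $x_c\neq0$ then $P<1$, and either $(a,\ell) = (2,1)$, or $D$ is special and $(a,\ell) = (1,\frac12)$. In every case \eqref{P} gives $f(D)\geq1$.

\subsection{The tail.}

Now let $D$ have no centre on $M^\flat$, and suppose that $f(D)<1$. The implied constants in this subsection are absolute.

\emph{Step 1: the clusters are bounded.} We have
$$\tfrac{13}{72}k^2 + \tfrac{5}{12}k - \chi k(k-1) = \tfrac{43}{72}\kappa.$$
So when we insert \eqref{disc1} and Lemma \ref{tree} into the definition of $f(D)$, the terms in $\varphi_0$ cancel, and we obtain
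$$f(D)\geq\av{F} + \max\left(0,\tfrac{w}{12} - 1 - \av{k}\right),$$
where
$$F := \left(\tfrac{5}{12} - 3\delta\right)\kappa + \left(\tfrac{35}{72} - \tau + 2\delta\right)m^2 - \tfrac98 + b.$$
The coefficient of $m^2$ exceeds $\frac1{20}$. If $k\geq3$ then $\kappa\geq\max(2.99,k/2)$, and so $F\geq\frac{\kappa}{30} + \frac{m^2}{20}$. If $k = 2$, then $F\geq0.4$ for a cuspidal pair, $F\geq0.6$ for a nodal pair, and $F\geq\frac{m^2}{20} - 0.3$ when $m\leq-4$. Thus always $F\geq(k+m^2)/100$.

It follows that $\av{k+m^2} = O(1)$, and then that $w = O(1)$. The distance between two branch points of the tree is the valuation of a cross-ratio of roots, so every $\ell_c$ is at least $1/(2\cdot w!)$. Hence there are $O(1)$ clusters, and all $k_c$ and $m_c$ are $O(1)$.

\emph{Step 2: an integral model.} All but $O(1)$ of the roots are therefore $K$-rational and lie in no cluster. Any three of these determine $o$, so $o$ is the unit disc in a $K$-rational coordinate in which all roots are integral. In particular $\varphi_0\in\Z$. Since $N\varphi_0 = -\av{m\mu} = O(1)$, we get $\varphi_0 = 0$. The reduction of $\Delta$ has simple roots, so neither $A$ nor $B$ reduces to zero. For a $K$-rational pair this means that $3\nu(A) = 2\nu(B)\in6\Z$. After rescaling by a power of $\pi$ we have a normalized pair in $V(\OO_K)$.

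Let $Z\subseteq V$ be the closure of the $G$-translates of its reduction, and let $z := \mathrm{codim}\,Z$. The pullback of $dA\,dB$ to $G\times\mathrm{Spec}\,\OO_K$ is the wedge of $\Omega$ with an invariant volume form on $G$. Along the special fibre the map to $V$ has rank at most $\dim Z + 1$, so this pullback vanishes to order at least $z-1$. That is,
\begin{equation}\label{codim}
a\geq z.
\end{equation}

The multiple roots of the reduction have total multiplicity $O(1)$, and $V$ surjects onto the jets of order $O(1)$ at these points. The Tjurina algebra of a singular point is generated by $1$ and $x$ as a module over the polynomials in $t$, and is killed by $\Delta$. So if the reduction is a minimal Weierstrass equation, then its singularities are rational double points and are deformed versally. But the reduction is not in $V^\flat$. Hence either it is non-minimal, which is a condition of codimension $4+6-1 = 9$, or it has a nontrivial stabilizer. In the second case $A$ and $B$ are eigenvectors of a nontrivial element of $\PGL_2$, and $\dim Z\leq5d+5$. Either way $z\geq9$.

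The condition $\mathrm{ord}\,\Delta\geq k$ at a given point has codimension at least $5k/6$. Indeed, either $\mathrm{ord}\,A\geq k/3$ and $\mathrm{ord}\,B\geq k/2$, or else these orders are $2r$ and $3r$ with $6r<k$, and the codimension is $5r + (k-6r)$. Letting the point vary, we conclude that
$$z\geq9,\qquad k_c\leq\tfrac65(z+1)\text{ for all }c.$$

\emph{Step 3: comparison.} Take $\xi := 1/(z+3)$. We claim that every cluster satisfies
\begin{equation}\label{compare}
P\leq\left(1 - \tfrac1z\right)Q_\xi.
\end{equation}
First, $(1-\frac1z)(\frac{11}{36} + \frac\xi6)\geq0.28>\zeta$. (For $z\geq12$ one may drop $\xi$, and $z = 9,10,11$ are checked directly.) If $k = 2$, the right side of \eqref{compare} is therefore at least $0.38 + 0.28m^2$. The left side is at most $0$, $1$, or $0.73 + 0.253m^2$ according as $m = 0$, $m = 2$, or $m\leq-4$. So \eqref{compare} holds for $k = 2$.

If $k\geq3$ then, since $3\delta<\frac1{216}$, it suffices to show that
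$$g(k) := \left(1-\frac1z\right)\left(\frac{5k}{12} + \frac{\xi k(1-\xi k)}{2} - \frac98\right) - \frac{13k^2}{72z}\geq\frac{k}{216}.$$
Because $g$ is concave we need only check the endpoints. For $z\geq9$ we have
\begin{align*}
z\cdot g(3) &= \frac{z-1}{8} + \frac{3z(z-1)}{2(z+3)^2} - \frac{13}{8}\geq\frac{z-8}{8}\geq\frac{z}{72},\\
z\cdot g\left(\tfrac65(z+1)\right) &\geq\frac{(z-1)(2z-3)}{4} - \frac{13(z+1)^2}{50}\geq\frac{z(z+1)}{180},
\end{align*}
where in the second line we used $\xi k\leq\frac65$. This proves \eqref{compare}.

Finally \eqref{P}, \eqref{compare}, Lemma \ref{discrepancy}, and \eqref{codim} give
$$f(D)\geq a - \left(1-\tfrac1z\right)\av{Q_\xi}\geq\frac az\geq1,$$
a contradiction. Theorem \ref{main} thus follows from Lemmas \ref{bog} and \ref{discrepancy}.\qed

\section{The discrepancy estimate.}\label{discsection}

\begin{proof}[Proof of Lemma \ref{discrepancy}.]
Let $I$ be a set of $10d+1$ roots. Write $\mathrm{Van}(I)$ for its Vandermonde determinant, and $\omega_I$ for the contraction of $\bigwedge_{i\in I}dt_i$ with the vector fields $\partial_t$, $t\partial_t$, $t^2\partial_t$. We claim that
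\begin{equation}\label{jacobian}
\Omega = \frac{\mathrm{const.}}{\Res\cdot\mathrm{Van}(I)}\cdot\prod_{i\in I}\frac{\Delta'(t_i)A(t_i)}{B(t_i)}\cdot\omega_I.
\end{equation}
Indeed, send a tangent vector $(\dot A,\dot B)$ to the form $U := 3B\dot A - 2A\dot B$, of degree $10d$. The kernel is spanned by the Euler field $(2A,3B)$, and this Koszul complex has determinant $\mathrm{const.}\cdot\Res$. Evaluating $U$ on $I$ has determinant $\mathrm{Van}(I)$. At a root of $\Delta$ we have $-\Delta'\dot t_i = \dot\Delta = -27(B/A)U$. Multiplying these determinants and contracting with $\mathfrak{sl}_2$ gives \eqref{jacobian}.

Let $y_c := |I\cap c|$. By \eqref{jacobian} and Lemma \ref{tree},
\begin{equation}\label{exact}
a = \left(10d+1-\frac N6\right)\varphi_0 + \left\langle y(k-1) - \frac{y(y-1)}{2} - \frac{(k+y)\mu}{6}\right\rangle + \nu(\omega_I).
\end{equation}
Order the roots so that every cluster is an interval. Write $\bigwedge dt_i$ in terms of the first element of $I$ and the logarithmic differentials of the differences of consecutive elements. These one-forms are integral, and take integral values on our three vector fields. Since $c$ contains at least $y_c - 1$ consecutive pairs,
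\begin{equation}\label{treebound}
\nu(\omega_I)\geq\av{y-1}.
\end{equation}

Let $p := \frac56 + \xi$. Choose $u\in[0,1)$ uniformly at random, and put $t_i$ into $I$ when $\lfloor pi+u\rfloor>\lfloor p(i-1)+u\rfloor$. Then $y_c$ has mean $pk_c$ and variance at most $\frac14$. For $\xi = 1/N$ we have $|I| = 10d+1$, as required. Under the hypothesis of the last sentence of the lemma we may use any $\xi\in[0,\frac16]$, by correcting the size of $I$ with roots that lie in no cluster.

Insert \eqref{treebound} into \eqref{exact}, take expectations, and use $\av{k\mu} = \av{k^2-m^2} + N\varphi_0$. We get
$$a\geq\left(10d+1-\frac{(2+p)N}{6}\right)\varphi_0 + \left\langle\left(p-\frac{p^2}{2}\right)k^2 + \frac{pk}{2} - \frac{1+p}{6}(k^2-m^2) - \frac98\right\rangle.$$
The expression in angle brackets is $Q_\xi$. For $\xi = 1/N$ the coefficient of $\varphi_0$ is $(13N+30)/36 = (2N-2)\chi$, and $Q_\xi\geq Q_0$. This proves everything except the term involving $w$. For that term it suffices to show that $\nu(\omega_I)$ has expectation at least $\frac w{12} - 1$, and to use this in place of \eqref{treebound}.

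In a $K$-rational coordinate $x$, the Galois invariant disc $o$ contains the average of the conjugates of any of its points. So we may assume that $o = \{\nu(x)\geq r\}$ with $r\in\Q$, and that $t$ is a M\"obius transform of $\pi^{-r}x$ with complex coefficients. Put $z_i := x_i^{\pm1}$ and $\eta_i := \pi^{\mp r}dz_i$, with the upper sign for the roots inside $o$ and the lower sign for the others. Each $dt_i$ is an integral combination of $\eta_i$ and $d\log\pi$. So $\omega_I$ is an integral combination of wedges of such forms, each of which contains $\eta_i$ for all but at most four $i\in I$.

Consider a Galois orbit of size $n\geq2$, and write one of its $z_i$ as $\sum_{j=0}^{n-1}c_j\pi^{j/n}$ with $c_j\in K$. All the $\eta_i$ in this orbit are complex linear combinations of the $n$ forms $\pi^{\mp r}d(c_j\pi^{j/n})$. The nonzero ones among these have nonnegative valuations, which are distinct and lie in one coset of $\frac1n\Z$. A wedge of $n'$ of these $\eta_i$ therefore has valuation at least
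$$\frac{n'(n'-1)}{2n}\geq\frac14\left(n'-\frac n2\right).$$
Summing over orbits, the expectation of $\nu(\omega_I)$ is at least $\frac14(\frac56w - 4 - \frac12w) = \frac w{12} - 1$.
\end{proof}

\section{The Bogomolov estimate.}\label{bogsection}

\subsection{Theta functions.}

Let $n\geq2$. The group $E[n]$ acts by translation on $\PP(H^0(E,\OO(nO)))$. This is the Heisenberg representation: it is irreducible and rigid, and $E[n]$ is its own centralizer. So in a family of elliptic curves these spaces form a flat projective bundle with finite monodromy, on which $E[n]$ acts by flat automorphisms. Twisting by a Selmer class $s$ of order $n$ gives another such bundle $\PP_s$ over $\{\Delta\neq0\}$.

Near a nodal fibre $s$ is trivial, so $\PP_s$ extends using the sections of $\OO(nO)$ on the Weierstrass model. On the Tate curve $\CC^\times/q^\Z$, with coordinate $u$, a flat projective frame is given by
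$$\vartheta_r := \sum_{i\equiv r\bmod n}(-u)^iq^{i(i-n)/2n},\qquad r\in\Z/n.$$
These span the eigenlines of $\boldsymbol{\mu}_n$, and $E[n]/\boldsymbol{\mu}_n$ permutes them cyclically. The extension has frame $q^{\alpha_r}\vartheta_r$, where $\alpha_r := r(n-r)/2n$ for $0\leq r<n$. Since we work projectively, we subtract a constant from the $\alpha_r$ to make their sum zero. The second difference of $\alpha_r$ is $\one_{r=0} - \frac1n$. So for $x\in\frac1n\Z/\Z$, Parseval gives
\begin{equation}\label{C}
C_n(x) := \sum_{r\in\Z/n}\alpha_r\alpha_{r-nx} = \frac1{16n}\sum_{r=1}^{n-1}\frac{e^{2\pi irx}}{\sin^4(\pi r/n)},\qquad C_n(0) = \frac{(n^2-1)(n^2+11)}{720n}.
\end{equation}
The Weierstrass basis $1,x,y,x^2,\ldots$ has pole orders $0,2,3,\ldots,n$. The sum of the squares of their deviations from their mean is
\begin{equation}\label{v}
v_n := \frac{(n^2-1)(n^2+12)}{12n} = 60\cdot\frac{n^2+12}{n^2+11}\cdot C_n(0).
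\end{equation}

\subsection{The generic splitting type.}

The following is a weak form of Theorem 5.4 of de Jong-Friedman's \cite{dJF}.

\begin{lem}\label{gaps}
Let $(A,B)$ be general and let $s$ have exact order $n$. Write $\PP_s = \PP(\VV)$ with $\VV = \bigoplus\OO(e_i)$ and $e_1\leq\cdots\leq e_n$. Then: $e_{i+1} - e_i\leq1$ for all $i$.
\end{lem}

\begin{proof}
Otherwise there is a Harder-Narasimhan subbundle $0\neq\FF\neq\VV$, varying algebraically with $(A,B,s)$, such that all summands of $\mathcal{H}om(\FF,\VV/\FF)$ have degree at most $-2$.

Let $U = 3B\dot A - 2A\dot B$ as before, and let $W := 3BA' - 2AB'$. The form $W$ has degree $10d-2$, and it is squarefree for general $(A,B)$, since a double zero at a given point imposes two conditions. The vector field $(\dot A,\dot B) - (U/W)\partial_t$ along $\PP^1$ kills $j$. In particular it is tangent to $\Delta = 0$, where the connection has logarithmic poles. Now $U$ is an arbitrary form of degree $10d$. By partial fractions, these vector fields are spanned by ones with at most a single simple pole. Differentiating $\FF$ along such a field gives a map $\FF\to\VV/\FF$ with at most a single simple pole, which must vanish. So $\FF$ is flat along the level sets of $j$.

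Trivialize the flat structure on a finite cover of $V\times\PP^1$. There $\FF$ becomes a rational map to a Grassmannian, and its coordinates generate a finite extension of $\CC(j)$. For any given $j_0\neq0,1728,\infty$ and general $(A,B)$, the map $j : \PP^1\to\PP^1$ is unramified above $j_0$. It has ramification indices $3$ and $2$ above $0$ and $1728$, and the flat structure is unramified away from $\Delta = 0$. So our extension is ramified only above $0,1728,\infty$, with indices dividing $3$ and $2$ above the first two. Thus $\FF$ is a single-valued function of the period in the upper half plane.

Fix a general $(A,B)$, and let $\Pi := \pi_1(\{\Delta\neq0\})$. We have shown that $\FF$ is invariant under the kernel of $\Pi\to\SL_2(\Z)$. Degenerating to a cuspidal pair, we find a subgroup of $\Pi$ which surjects onto $\SL_2(\Z)$ and on which $s$ is trivial. The kernel acts on $\PP_s$ by translations, through an $\SL_2(\Z)$-stable subgroup of $E[n]$, which must be some $E[n']$. Then $s$ modulo $E[n']$ is inflated from $\SL_2(\Z)$, and it is trivial on our subgroup, so it is zero. Hence $n's = 0$ and $n' = n$. This contradicts the irreducibility of the Heisenberg representation.
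\end{proof}

\subsection{Chern classes.}

We use the following theorem of Moriwaki \cite{Mor}. Let $\mathcal{Z}\to Y$ be a surjective projective morphism of smooth complex quasi-projective varieties, of relative dimension one. Let $\VV$ be a bundle of rank $n$ on $\mathcal{Z}$ which is semistable on some smooth fibre. Then the pushforward to $Y$ of
$$\Bog(\VV) := 2c_2(\VV) - \frac{n-1}{n}c_1(\VV)^2 = -\frac1n\,\mathrm{ch}_2(\mathrm{End}\,\VV)$$
is weakly positive, and in particular pseudoeffective. Note that $\Bog$ depends only on $\PP(\VV)$, and that $\Bog(\bigoplus\OO(D_r)) = -\sum D_r^2$ when $\sum D_r = 0$.

\begin{lem}\label{one class}
Let $s\in H$ have order $n\geq2$. Let $\beta_c := v_n/36$ for a cuspidal pair, $\beta_c := 2C_n(0) + 2C_n(x_c(s))$ for a nodal pair, and $\beta_c := 0$ otherwise. Then:
$$\bigl[(C_n(0) + O_n(N^{-1}))\kappa - \beta\bigr] - g_nS$$
is pseudoeffective for large $d$, where $g_2 = 0$ and $g_n\gg_nN$ for $n>2$.
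\end{lem}

\begin{proof}
Pass to a normal finite cover $M'$ of $\Mbar$, over whose function field $(A,B)$, $s$, and the roots are defined. We may discard subsets of codimension two from $M'$, and we push forward to $\Mbar$ at the end. Let $\mathcal{C}\to M'$ be the stable curve of genus zero marked by the roots, with sections $\sigma_i$ and cotangent classes $\psi_i = -\sigma_i^2$. Its nodes correspond to the edges of the tree. The $\psi_i$ are pseudoeffective, and the standard relation on $\Mbar_{0,N}$ reads $\sum\psi_i = [\kappa]$.

Let $\mathcal{Z}\to\mathcal{C}$ be a smooth alteration which trivializes the flat structure of $\PP_s$. We enlarge $\mathcal{Z}$ and $M'$ as needed to make the rational multiples of divisors below integral, and we divide all classes by the degrees of these covers. We will extend $\PP_s$ from the generic fibre to $\mathcal{Z}$ and apply Moriwaki's theorem. Changing the extension above a divisor $D$ changes the pushforward of $\Bog$ by a multiple of $D$, which may be computed over a disc transverse to $D$.

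\emph{The flat extension.} Start from the trivial bundle given by the flat structure. Modify it along the preimage of each $\sigma_i$ to $\bigoplus\OO(-\alpha_r\sigma_i)\vartheta_r$. The $\sigma_i$ are disjoint, so $\Bog$ pushes forward to $C_n(0)\sum\psi_i = [C_n(0)\kappa]$.

Next let $c$ be a pair. Contracting the corresponding component of $\mathcal{C}$ gives a smooth point with two sections $\sigma_1,\sigma_2$ through it, say $t = \pm\varepsilon$, where $\nu(\varepsilon) = \ell_c$. We recover $\mathcal{C}$ by blowing up $(t,\varepsilon)$. The exceptional Cartier divisor $\Theta$ has $\Theta^2 = -\ell_c$ and $\Theta\cdot\sigma_1 = \Theta\cdot\sigma_2 = \ell_c$.

\emph{Nodal pairs.} The eigenlines of $\boldsymbol{\mu}_n$ at $\sigma_1$ and at $\sigma_2$ are the same, and their labels differ by $\pm nx_c(s)$. So near $\Theta$ the flat extension is $\bigoplus\OO(-\alpha_r\sigma_1 - \alpha'_r\sigma_2)$, with $\alpha'_r := \alpha_{r\mp nx_c(s)}$. Twist the $r$-th summand by $-(\alpha_r+\alpha'_r)\Theta$. This lowers $\Bog$ by $\ell_c\sum(\alpha_r+\alpha'_r)^2 = \ell_c\beta_c$.

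\emph{Cuspidal pairs.} Here $s$ is trivial near the pair, and the monodromy is that of
$$y^2 = x^3 - 3\varepsilon^{2/3}x + 2t.$$
So after a finite base change the flat structure near $\Theta$, together with its exponents along $\sigma_1$ and $\sigma_2$, is that of this family. If $u$ is a local equation for $\Theta/6$, then the coordinates $x/u^2$, $y/u^3$ give a Weierstrass family which is nodal along $\sigma_1+\sigma_2$ and smooth elsewhere. The flat extension therefore has frame $1,x/u^2,y/u^3,\ldots$. Replace it by the extension with frame $1,x,y,\ldots$. By \eqref{v} this lowers $\Bog$ by $-\Theta^2v_n/36 = \ell_c\beta_c$.

\emph{Special divisors.} Let $D$ be special and $n>2$. Make a base change of degree $O_n(1)$ of the transverse disc, so that the two roots and $s$ are defined and the monodromy around the special fibre is trivial. The extension constructed so far then descends to a bundle $\PP(\VV)$ on the product of $\PP^1$ with the disc: near the pair it has frame $(t-\varepsilon)^{\alpha_r}(t+\varepsilon)^{\alpha'_r}\vartheta_r$. We claim that its special fibre $\VV_0$ is very unstable.

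Since $D$ is special we have $2s = -(s\cdot\gamma)\gamma$, and so $2s$ is trivial away from the pair. The torsor $s$ therefore has an involution there, locally of the form $e\mapsto e_0 - e$ with $e_0\in E[n]$. The class of $e_0$ modulo $2E[n]$ is monodromy invariant. The monodromy away from the pair is still $\SL_2(\Z)$, as one sees by forming a cuspidal pair elsewhere. So $e_0\in2E[n]$, and near each remaining nodal fibre $e_0\in\boldsymbol{\mu}_n\cap2E[n] = 2\boldsymbol{\mu}_n$. Hence the involution is $[-1]$ in suitable local trivializations, including at the nodal fibres.

Its two eigenspaces have different ranks, both positive since $n>2$. So they define flat subbundles $\VV^\pm\subseteq\VV_0$. By the residue theorem their slopes differ by $r_nN + O_n(1)$, where $r_n$ is the contribution of one nodal fibre. We may compute $r_n$ from the trivial torsor, for which the bundle is $\OO\oplus\OO(-2d)\oplus\cdots\oplus\OO(-nd)$. Its even and odd parts have slopes differing by $d$ or $2d$, so $r_n\geq\frac1{12}$. Now replace $\VV$ by the kernel of $\VV\to\mathcal{Q} := \VV_0/\VV^+$. This lowers $\Bog$ by
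$$2\,\mathrm{rk}(\mathcal{Q})\cdot\bigl(\mathrm{slope}(\VV_0) - \mathrm{slope}(\mathcal{Q})\bigr)\gg_nN,$$
and the base change costs only a factor $O_n(1)$.

\emph{Semistability.} It remains to make the generic fibre semistable. Fix $i$. If the summands of the generic $\VV$ do not all have the same degree, then some coordinate functional of our frame at $\sigma_i$ is nonzero on the part of top degree. Passing to its kernel lowers one top degree by one, and raises one exponent $\alpha_r$ at $\sigma_i$ by one. By Lemma \ref{gaps}, after at most $n^2$ steps the generic fibre is projectively trivial.

Carry out the above construction with these altered exponents at $\sigma_i$, omitting the modifications attached to pairs that contain $t_i$. The class of the flat extension changes by $O_n(1)\psi_i$, and the slopes in the special case change by $O_n(1)$. Moriwaki's theorem now applies. Finally average over $i$. Each pair is omitted for only two values of $i$, and $\beta_c\ll_n\kappa_c$, so the lemma follows.
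\end{proof}

\subsection{Averaging over $H$.}

\begin{proof}[Proof of Lemma \ref{bog}.]
Write $n_s$ for the order of $s$. We first find positive rational numbers $\lambda_s$, for $0\neq s\in H$, such that every character $x$ of $H$ satisfies
\begin{equation}\label{weights}
\sum_s\lambda_sC_{n_s}(x(s)) = \one_{x=0} - \frac1{|H|}.
\end{equation}
Let $c_n\in\Q$ be the average of $\sin^{-4}(\pi r/n)$ over $r\in(\Z/n)^\times$. Give each generator of a cyclic subgroup $\Gamma$ of order $n\geq2$ the weight $16n\,y_\Gamma/|(\Z/n)^\times|$, with $y_\Gamma$ to be determined. By \eqref{C}, the left side of \eqref{weights} is
$$\sum_{0\neq s\in H}e^{2\pi ix(s)}\,c_{n_s}\sum_{\Gamma\ni s}y_\Gamma.$$
So we need $\sum_{\Gamma'\supseteq\Gamma}y_{\Gamma'} = 1/(|H|\,c_{|\Gamma|})$ for every $\Gamma$. This determines the $y_\Gamma$ by downward induction. Positivity is clear if $|H|$ is prime. For the other orders we use the following values, which come from the formula for $C_n(0)$ by M\"obius inversion:
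$$\begin{array}{c|ccccccccccc}
n&2&3&4&5&6&8&9&10&12&15&25\\\hline
c_n&1&16/9&4&24/5&16&24&80/3&56&112&144&440
\end{array}$$
In our groups each $\Gamma$ has prime index in at most three cyclic subgroups $\Gamma'$, and for these $c_{|\Gamma'|}\geq4c_{|\Gamma|}$. By induction $y_\Gamma\geq(1-\frac34)/(|H|\,c_{|\Gamma|})>0$.

Put $\rho := \sum\lambda_sv_{n_s}$. By \eqref{v} and \eqref{weights} we have $\rho>60(1-1/|H|)$, which is at least $52.5$ when $|H|\geq8$. When $|H| = 7$ we have $\rho = 60\cdot\frac67\cdot\frac{61}{60} = \frac{366}{7}$. So in all cases
$$\theta := \frac{52+480\delta}{\rho}<1,\qquad\tau := \frac\theta2\left(1-\frac1{|H|}\right)<\frac{13}{30} + 4\delta.$$
Sum the classes of Lemma \ref{one class} with weights $\theta\lambda_s/2$. The $\beta_c$ sum to $\theta\rho/72 = b_c$ for a cuspidal pair, and by \eqref{weights} they sum to $4\tau - \theta\cdot\one_{x_c\neq0} = b_c$ for a nodal pair. If $S\neq0$ then $H$ has an element of order greater than $2$, so the $g_n$ sum to at least $1$ for large $d$. Hence $[(\tau+\frac\delta2)\kappa - b] - S$ is pseudoeffective.

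It remains to note that $[\kappa]$ is big. By \eqref{jacobian} the roots give a map from an open subset of $M'$ to $M_{0,N}$ which is generically finite onto its image. We have $[\kappa] = \sum\psi_i$, and each $\psi_i$ is base point free on $\Mbar_{0,N}$ and embeds $M_{0,N}$ in $\PP^{N-3}$. Adding $\frac\delta2[\kappa]$ completes the proof.
\end{proof}

\renewcommand{\refname}{References.}
\end{document}
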